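\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{typearea}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\avol}{\widehat{\mathrm{vol}}}

\begin{document}
\title{Uniform Mordell--Lang without a bound on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 11G50, 14G05, 14G40}

\begin{abstract}
Let $Y$ be a subvariety of general type of an abelian variety in characteristic $0$. We show that its intersection with a group of rank $r$ is covered by $c^{1+r}$ cosets contained in $Y$, where $c$ depends only on the dimension and the canonical volume of $Y$. Thus a birational invariant can replace the degree in the uniform Mordell--Lang theorem. This follows from a bound that is uniform over all quotients of the ambient abelian variety.
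\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $F$ is an algebraically closed field of characteristic $0$ and varieties are irreducible. A \emph{coset} is a translate of an abelian subvariety.

Mazur \cite{Mazur} asked whether a curve of genus $g\ge2$, embedded in its Jacobian, meets a group $\Gamma$ of finite rank in at most $c(g)^{1+\rk\Gamma}$ points. Dimitrov, Gao and Habegger proved this for curves of large height \cite{DGH1}, and deduced the general case from the relative Bogomolov conjecture \cite{DGH2}. K\"uhne \cite{Kuhne} made the result unconditional, and Yuan \cite{YuanBig} gave another proof. It was then extended to all dimensions.

\begin{theorem}[Gao--Ge--K\"uhne \cite{GGK}]\label{ThmGGK}
Let $X$ be a subvariety of degree $D$ of a polarized abelian variety $A$ of dimension $g$ over $F$, and let $\Gamma\subseteq A(F)$ be a subgroup of finite rank. Then $X(F)\cap\Gamma$ is covered by at most $c(g,D)^{1+\rk\Gamma}$ cosets contained in $X$.
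\end{theorem}

More recently Yu, Yuan and Zhou \cite{YYZ} found explicit constants for curves in their Jacobians, and Han, Luo and Yu \cite{HLY} treated semiabelian varieties.

The degree in Theorem~\ref{ThmGGK} is not controlled by the birational geometry of $X$. For example, let $C$ be a curve with three independent maps $f_1,f_2,f_3$ to an elliptic curve $E$. The images of $(f_1,nf_2+f_3)\colon C\to E^2$ have bounded geometric genus and unbounded self-intersection. So their degrees tend to infinity, whichever polarizations one chooses. In this paper we remove the dependence on the degree.

\subsection{Main result}

\begin{theorem}\label{MainThm}
For all $g,D\ge1$ there is a constant $c(g,D)$ such that the following holds. Let $X$ be a subvariety of degree at most $D$ of a polarized abelian variety $A$ of dimension at most $g$ over $F$. Let $\phi\colon A\to B$ be any homomorphism of abelian varieties, and let $\Gamma\subseteq B(F)$ be a subgroup of finite rank. Then $\phi(X)(F)\cap\Gamma$ is covered by at most
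\[
c(g,D)^{1+\rk\Gamma}
\]
cosets contained in $\phi(X)$.
\end{theorem}

Theorem~\ref{ThmGGK} is the case $\phi=\mathrm{id}$. In general the degree of $\phi(X)$ is unbounded and $\phi^{-1}(\Gamma)$ has infinite rank, so Theorem~\ref{ThmGGK} gives no uniform bound on either side of $\phi$.

The \emph{canonical volume} of a variety is the volume of the canonical bundle of a smooth projective model. A subvariety of an abelian variety is of general type exactly when its stabilizer is finite, and one can always divide by the stabilizer.

\begin{theorem}\label{ThmVolume}
For all $d,V\ge1$ there is a constant $c(d,V)$ such that the following holds. Let $Y$ be a subvariety of general type of an abelian variety $B$ over $F$, of dimension $d$ and canonical volume at most $V$. For every subgroup $\Gamma\subseteq B(F)$ of finite rank, $Y(F)\cap\Gamma$ is covered by at most $c(d,V)^{1+\rk\Gamma}$ cosets contained in $Y$.
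\end{theorem}

In low dimension this says the following.
\begin{enumerate}
\item[(i)] For curves only the geometric genus matters. Thus if $C$ has genus $g$ over a number field $k$, then $\#C(k)\le c(g)^{1+\rk B(k)}$ for every quotient $B$ of its Jacobian over $k$ with $\dim B\ge2$.
\item[(ii)] For surfaces only the Euler characteristic $\chi(\mathcal O)$ of a smooth model matters, by the Bogomolov--Miyaoka--Yau inequality.
\end{enumerate}

Our constants are ineffective, so we do not improve the explicit bounds of \cite{YYZ}. Also, Theorem~\ref{MainThm} treats one quotient at a time. One would like a uniform bound for all quotients of dimension greater than $\dim X$ taken together, that is, a uniform Zilber--Pink theorem. We do not prove this, even for curves. The qualitative statement is due to Habegger and Pila \cite{HP} for curves over $\Qbar$, and has been announced in general in \cite{OpenAI}. See \cite{DP} for bounds that depend on a prime of good reduction.

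\subsection{The method}
We argue by contradiction in an ultrapower of $\Qbar$. The points in question have heights of several orders of magnitude, and we separate these using the gap principle of \cite{GGK}. This replaces $X$ by a product of varieties with widely spaced weights. It replaces $\phi$ by a homomorphism of bounded norm but unbounded denominator.

Orders of magnitude that vary with the point are handled by the method of Vojta \cite{Vojta}, Faltings \cite{Faltings} and R\'emond \cite{Remond1}. As in \cite{YuanVojta}, small sections come from Yuan's bigness theorem. The necessary estimates are in \S\ref{SecHeights}.

The other orders of magnitude may be those of the heights of the varieties themselves. For these we need a Bogomolov property for homomorphisms that do not vary in any bounded family. This is Proposition~\ref{PropHeight}, the main new ingredient. Like Ullmo \cite{Ullmo} and Zhang \cite{Zhang98}, we use that the difference map contracts the diagonal. We exploit this through the negative part of an arithmetic Fujita approximation. The two cases are combined in \S\ref{SecProof}, and \S\ref{SecSpec} passes to arbitrary $F$.

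Compactness arguments for real homomorphisms go back to R\'emond \cite{Remond2} and Habegger \cite{Habegger}, and Proposition~\ref{PropNondeg} is a uniform version of a non-degeneracy statement that they derive from Ax's theorem. Bogomolov properties with real coefficients appear in DeMarco--Mavraki \cite{DM}. For related uses of limiting height functions and of the product theorem, see \cite{LLY} and \cite{BDK}.

\section{Heights on weighted products}\label{SecHeights}

\subsection{Basic setup}
We use adelic $\QQ$-line bundles on projective varieties over $\Qbar$ \cite{Zhang95}, with absolute heights and intersection numbers. Sums over places are normalized accordingly. Omitting a bar means forgetting the metric. A real number $t$ also denotes the trivial bundle with constant height $t$, placed at the archimedean places. A section is \emph{small} if its norm is at most $1$ everywhere, and $\bar V$ is \emph{effective} if a positive multiple has a non-zero small section. \emph{Nef} means semipositive with non-negative heights.

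Let $\bar N,\bar N',\bar N_j$ be nef on a variety of dimension $n$. We use four known facts.
\begin{enumerate}
\item[(A1)] Intersection numbers of nef bundles are non-negative. If $s\ne0$ is a section of $V$, then
\[
\bar N_1\cdots\bar N_n\cdot\dv(s)\le\bar N_1\cdots\bar N_n\cdot\Bigl(\bar V+\sum_v\log\|s\|_{v,\sup}\Bigr).
\]
\item[(A2)] (Zhang \cite{Zhang95}.) Suppose $N$ is ample. The essential minimum of $h_{\bar N}$ lies between $\bar N^{n+1}/((n+1)N^n)$ and $\bar N^{n+1}/N^n$. If $t>0$ and $m$ is large and divisible, the small sections of $m(\bar N+t)$ are Zariski dense in $H^0(mN)$. (Take a basis of small sections of $m(\bar N+t/2)$, and roots of unity as coefficients.)
\item[(A3)] (Yuan \cite{Yuan08}.) For $t\ge0$,
\[
\avol(\bar N-\bar N'+t)\ge\bar N^{n+1}-(n+1)\bar N^n\bar N'+(n+1)t\,(N^n-nN^{n-1}N').
\]
A bundle of positive arithmetic volume is effective.
\item[(A4)] (Arithmetic Fujita approximation \cite{Chen,Yuan09}; for adelic bundles see \cite[\S5.2]{YZ}.) If $0<y<\avol(\bar V)$, then on some normal birational model $\bar V=\bar N+\bar E$, where $\bar E$ is effective, $\bar N$ is nef, $N$ is ample and $\bar N^{n+1}>y$.
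\end{enumerate}

We polarize an abelian variety $A$ by a symmetric ample $\QQ$-line bundle $H$ with its canonical metric, and write $|\cdot|^2$ for the N\'eron--Tate height on $A(\Qbar)\otimes\RR$. An \emph{affine map} $u\colon A\to B$ has the form $z\mapsto\phi z+b$ with $\phi\in\Hom(A,B)\otimes\QQ$ and $b\in B(\Qbar)\otimes\QQ$. If $nu$ is a morphism, put $\bar L_u=n^{-2}(nu)^*\bar H_B$. This bundle is nef, its height is $|u(\cdot)|^2$, and
\[
\bar L_{u+u'}+\bar L_{u-u'}=2\bar L_u+2\bar L_{u'}.
\]
The \emph{singular values} of $u$ are those of $\phi$ on Lie algebras, for the two Riemann forms. They are the same at all archimedean places. If $\|u\|$ is the largest one, then $\|u\|^2\bar H_A-\bar L_\phi$ is nef. For a subvariety $X\subseteq A$, let $\langle X\rangle$ be the abelian subvariety generated by $X-X$, let $X/A'$ be the image in a quotient $A/A'$, and put
\[
h(X)=\max\{1,h_{\mathrm{Fal}}(A)\}+\bar H^{\dim X+1}\cdot X.
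\]

Fix a non-principal ultrafilter on the positive integers. An \emph{internal} number, set, variety or map is a sequence of such objects, taken up to equality at almost all indices. Constructions are performed termwise, and facts such as (A1)--(A4) are applied termwise. The internal algebraic numbers form an algebraically closed field $K$. Varieties and morphisms \emph{over $K$} are the internal ones of bounded degree.

From now on \emph{real} refers to an ordinary real number. We write $a\ll b$ or $a=O(b)$ if $|a|\le cb$ for some real $c$, and $a=o(b)$ if this holds for all real $c>0$. We write $a\asymp b$ if $a\ll b\ll a$. \emph{Saturation} is the fact that a decreasing sequence of non-empty internal sets has non-empty intersection. It shows that a bound $O(\cdot)$ valid at every point of a countable intersection of internal sets is uniform there. A \emph{general} point is one outside some internal proper closed subset. A point is \emph{generic} over a subfield of $K$ if it lies in no proper closed subset defined over that subfield.

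For internal $T\ge1$ put $K_T=\{x\in K:h(x)\ll T\}$. If $T$ is infinite, put $K_{<T}=\{x\in K:h(x)=o(T)\}$. These are algebraically closed fields. For $X\subseteq A$ over $K$ we have:
\begin{enumerate}
\item[(H)] The polarized pair $X\subseteq A$ has a model over $K_T$ if and only if $h(X)\ll T$. In that case $A(K_T)=\{P:|P|^2\ll T\}$, and a section $s$ of a fixed multiple of $H$ defined over $K_T$ satisfies $\sum_v\log\|s\|_{v,\sup}\le O(T)$. The same holds with $K_{<T}$ and $o(T)$.
\end{enumerate}
For $A$ this restates the comparison of the Faltings height with the modular height, and the comparison of canonical and naive metrics \cite{MZ}. For $X$ it then follows from (A2). Indeed, a variety with a dense set of $K_T$-points is defined over $K_T$. Conversely, the preimages of torsion points under a finite map to projective space over $K_T$ have height $O(T)$.

A \emph{weighted product} consists of polarized abelian varieties $(A_i,H_i)$ and subvarieties $Z_i\subseteq A_i$ over $K$, for $1\le i\le k$, together with internal numbers $T_i\ge1$. The $T_i$ are required to be squares of integers, and $T_i/T_j$ to be infinite or infinitesimal for $i\ne j$. Put
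\[
A=\prod A_i,\qquad Z=\prod Z_i,\qquad\bar H=\sum\bar H_i/T_i,\qquad d_i=\dim Z_i,\qquad d=\dim Z.
\]
Norms on $A$ refer to $H$. On $Z$ we have
\begin{equation}\label{EqVolume}
\nu:=H^d\asymp\prod T_i^{-d_i},\qquad\bar H^{d+1}\ll\nu\sum h(Z_i)/T_i.
\end{equation}
A subvariety of $A$ is \emph{split} if it is a product of subvarieties of the $A_i$ over $K$. A subset of $Z(K)$ is \emph{thin} if it lies in a finite union of proper split subvarieties of $Z$.

We consider internal affine maps $u\colon A\to B$, where $B$ is an abelian variety over $K$ with an internal polarization. Call $u$ \emph{bounded} if $\|u\|+|u(0)|\ll1$. Its \emph{rank} $\rk u$ is then the number of singular values that are not infinitesimal. Call it \emph{non-degenerate} on $Z$ if $L_u^d\cdot Z\gg\nu$. By Siu's inequality, this holds if and only if $L_u-\epsilon H$ is big on $Z$ for some real $\epsilon>0$.

\subsection{The index of a section}
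Let $s\ne0$ be an internal section of $mV$ on the normalization of $Z$. At a smooth point $P$ put
\[
\ind_P(s)=\min\frac1m\sum_iT_i|a_i|.
\]
The minimum is over the exponents $(a_1,\dots,a_k)$ occurring in the Taylor expansion of $s$, where $a_i$ is a multi-index for local parameters on $Z_i$.

\begin{lemma}\label{LemArithIndex}
Suppose $h(Z_i)\ll T_i$ for all $i$. Let $\bar V=\bar L_u-\bar L_{u'}+t$ with $u,u'$ bounded, and let $s\ne0$ be a small section of $m\bar V$. Let $P$ be a smooth point with $|P|\ll1$ and $h_{\bar V}(P)\le-\epsilon$ for a real $\epsilon>0$. Then $\ind_P(s)\gg1$.
\end{lemma}

\begin{proof}
By (H), both $Z_i$ and $P_i$ are defined over $K_{T_i}$. In suitable affine coordinates $(x,y)$ over this field, $P_i$ is the origin and $Z_i$ is given near $P_i$ by $y=G(x,y)$, where the polynomial map $G$ has no constant or linear terms. By the implicit function theorem, $x$ parametrizes a piece of $Z_i$ at each place $v$, on a polydisc of radius $r_{i,v}=c_v\max\{1,|G|_v\}^{-2}$. Here $c_v=1$ at finite places and $c_v\asymp1$ otherwise. So $\sum_v\log(1/r_{i,v})\ll T_i$.

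Let $v$ be finite. An analytic map from a disc to an abelian variety lands in a translate of the kernel of reduction; see \cite{Cherry}. There the canonical metric has a trivialization of constant norm. Hence so does $m\bar V$ on the product of our polydiscs.

Let $v$ be archimedean. A line through the centre of the $i$th polydisc gives a disc embedded in a curve of bounded degree in $A_i$. So this disc has bounded area for $H_i$. Shrink the polydisc by a real factor $\theta\le1/2$. By Cauchy's estimate its lift to $\Lie A_i$ then has diameter $O(\theta)$. The canonical metric has a quadratic potential on the Lie algebra. Therefore $m\bar V$ has a trivialization on the smaller polydisc whose logarithmic norm varies by $O(m\theta^2)$.

Take an exponent $(a_i)$ that realizes the index. Its coefficient is a well-defined non-zero element of the fiber of $mV$ at $P$. Bound it by Cauchy's inequality at all places and sum. We get
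\[
-mh_{\bar V}(P)\le O(m\theta^2)+\sum_i|a_i|\bigl(O(T_i)+\log(1/\theta)\bigr).
\]
Now choose $\theta$ so that the first term is at most $m\epsilon/2$.
\end{proof}

\begin{lemma}\label{LemGeomIndex}
There are a dense open set $U\subseteq Z$ with thin complement and a real $c$ with the following property. Let $\iota\colon C\to Z$ be an internal map from a smooth projective curve, with image meeting $U$. Let $s\ne0$ be a section of $mV$ on the normalization of $C\times Z$. Let $\tau$ be the index of $s|_{\{Q\}\times Z}$ at $\iota(Q)$ for general $Q$. Then the degree of $V$ on the graph of $\iota$ is at least $-c\tau\deg\iota^*H$.
\end{lemma}

\begin{proof}
Take resolutions of the $Z_i$ over $K$. As $H_i$ is big there, their cotangent bundles $\Omega_i$ admit maps to sums of copies of $cH_i$ that are fiberwise injective on dense open sets. This defines $U$. Choose $(a_i)$ realizing $\tau$. The corresponding leading term of $s$ along the graph is a non-zero section of $mV\otimes\bigotimes_i\mathrm{Sym}^{|a_i|}\iota^*\Omega_i$. So $mV+c\sum|a_i|H_i$ has non-negative degree on the graph.
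\end{proof}

We recall Faltings's product theorem \cite[Theorems 3.1 and 3.3]{Faltings}; see also \cite{Evertse}. Let $\Phi\ne0$ be a form of multidegree $(\delta_i)$ on $\prod\PP^{d_i}$ over $\Qbar$. Let $\mathcal Z_\sigma$ be the locus where its index, for the weights $1/\delta_i$, is at least $\sigma$. Suppose the ratios $\delta_i/\delta_{i+1}$ are large in terms of $\epsilon$ and the $d_i$. Then every common component $W$ of $\mathcal Z_\sigma$ and $\mathcal Z_{\sigma+\epsilon}$ is a product $\prod W_i$. The degrees and projective heights of the factors satisfy
\begin{equation}\label{EqProduct}
\deg W_i\le c,\qquad\sum\delta_ih_{\PP}(W_i)\le c\Bigl(h(\Phi)+\sum\delta_i\Bigr),
\end{equation}
where $c$ depends only on $\epsilon$ and the $d_i$.

For given $\sigma$ the number of such $W$ is bounded too. Indeed, let $W_i$ have codimension $e_i$. The equations of $\mathcal Z_\sigma$ have index at least $\epsilon$ along $W$, so they define a scheme of length $\gg\prod\delta_i^{e_i}$ at $W$. By B\'ezout's inequality \cite[Proposition 2.3]{Faltings}, the sum of these lengths over all $W$ with given $(e_i)$ is $\ll\prod\delta_i^{e_i}$.

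\begin{lemma}\label{LemZero}
Let $s\ne0$ be a section of $mV$ on $Z$, where $cH-V$ is nef for some real $c$. Let $\tau>0$ be real.
\begin{enumerate}
\item[(i)] The smooth points $P$ with $\ind_P(s)\ge\tau$ form a thin set.
\item[(ii)] Suppose that $h(Z_i)=o(T_i)$ for all $i$, that $s$ is small for $m\bar V$, and that $c\bar H+t-\bar V$ is nef with $t=o(1)$. Then for each such $P$, some $P_i$ is not generic in $Z_i$ over $K_{<T_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Factors with $d_i=0$ can be ignored. Choose finite maps $\pi_i\colon Z_i\to\PP^{d_i}$ over $K$, and over $K_{<T_i}$ in case (ii). Put $\pi=\prod\pi_i$, and let $\Phi$ be an equation of $\pi_*\dv(s)$. Its $i$th degree is $O(m/T_i)$. After replacing $s$ by a power and multiplying $\Phi$ by a monomial, we may assume that this degree is $\delta_i=c'm/T_i$ with $c'$ real.

We may also assume that $\pi$ is \'etale at $P$. Then $\pi(P)\in\mathcal Z_{(d+1)\epsilon}$, where $\epsilon=\tau/(c'(d+1))$. By counting dimensions, $\pi(P)$ lies on a common component of $\mathcal Z_{j\epsilon}$ and $\mathcal Z_{(j+1)\epsilon}$ for some $1\le j\le d$. This proves (i).

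For (ii), let $\bar G_i$ be the pullback of $\mathcal O(1)$ with the metric of the Weil height. The global logarithmic Mahler measure of $\Phi$ is $\prod\bar G_i^{d_i}\cdot\dv(s)$. By (A1) it is at most $m(c\bar H+t)\prod\bar G_i^{d_i}$. This is $o(m)$, since $(\bar H_i+\bar G_i)^{d_i+1}=o(T_i)$ by (A2) and (H). Also $\sum\delta_i=o(m)$, because every $T_i$ is infinite. Hence $h(\Phi)=o(m)$, and \eqref{EqProduct} gives $h_\PP(W_i)=o(T_i)$. So $W_i$ is defined over $K_{<T_i}$, and some $W_i$ is a proper subvariety.
\end{proof}

\section{A Bogomolov property for bounded affine maps}\label{SecBog}

\subsection{Numerical rank}
Let $W$ be a subvariety of a polarized abelian variety $(A,H)$, both over $K$, with no weights. For a bounded internal homomorphism $\psi$ on $A$ put
\[
\rho_W(\psi)=\max\{j:L_\psi^j\,H^{\dim W-j}\cdot W\gg1\}.
\]
Thus $\rho_A(\psi)=\rk\psi$. A tuple of homomorphisms is regarded as a map to a product, and we write $\rho(\psi\mid\psi')=\rho(\psi,\psi')-\rho(\psi')$. The following rules hold.
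\begin{enumerate}
\item[(R1)] The number $\rho_W(\psi)$ does not increase if we shrink $W$ over $K$, or follow $\psi$ by a bounded homomorphism. We have $\rho_W(\psi\circ q)=\rho_{q(W)}(\psi)$ for homomorphisms $q$ over $K$. Moreover $\rho$ is additive on products.
\item[(R2)] The function $\rho_W$ is submodular: $\rho(\psi\mid\psi',\psi'')\le\rho(\psi\mid\psi')$. If $j\le\rho(\psi)$, $j'\le\rho(\psi')$ and $j+j'=\rho(\psi,\psi')=\dim W$, then $L_\psi^jL_{\psi'}^{j'}\cdot W\gg1$.
\item[(R3)] Multiplying the factors of $\prod A_i$ by non-zero integers $n_i$ multiplies the homology class of $\prod W_i$ by $\prod n_i^{2\dim W_i}$.
\end{enumerate}
Rule (R1) follows from the monotonicity of products of nef classes, since every subvariety over $K$ is a component of a complete intersection over $K$. For (R2), the volume polynomial of finitely many nef classes is Lorentzian, and so is a limit of such polynomials. Its support is therefore the set of integral bases of a polymatroid \cite[Theorems 2.25 and 4.6]{BH}. When $H$ is one of the classes, the rank function of this polymatroid is $\rho_W$. Rule (R3) is clear.

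\begin{lemma}\label{LemLinear}
If $\rho_{G\times G}(\psi z-\psi z')\le\rho_G(\psi)$, then $\rk(\psi|_{\langle G\rangle})=\rho_G(\psi)$.
\end{lemma}

\begin{proof}
Put $\sigma_n=\rho_{G^n}(\psi z_1+\dots+\psi z_n)$. This sequence is non-decreasing by (R1), and $\sigma_2=\sigma_1$ by (R3). On $G^{n+1}$ let $a=\psi z_1$, $b=\psi z_2+\dots+\psi z_n$ and $c=\psi z_{n+1}$. Submodularity gives
\[
\rho(a,b,c)+\rho(a+b+c)\le\rho(a,b+c)+\rho(a+b,c),
\]
that is, $\sigma_{n-1}+\sigma_{n+1}\le2\sigma_n$. So the sequence is constant. For large $n$ the sum of $n$ copies of $G$ is a translate of $\langle G\rangle$.
\end{proof}

Return to a weighted product and a bounded affine map $u$ with linear part $\phi$. Put $\psi(z)=\phi(T_1^{1/2}z_1,\dots,T_k^{1/2}z_k)$. This is bounded for the unweighted polarization. By (R3), $u$ is non-degenerate on a split variety $W$ if and only if $\rho_W(\psi)=\dim W$.

For a split abelian subvariety $A'$ define
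\[
\df(A')=\rk(u|_{A'})-(\dim Z-\dim Z/A').
\]
Call $u$ \emph{reduced} on $Z$ if $\df(A')>0$ for every split $A'\ne0$. In that case $Z$ has finite stabilizer.

\begin{lemma}\label{LemReduce}
Let $A'$ be of maximal dimension among the split abelian subvarieties with $\df(A')\le0$, and let $q\colon A\to A/A'$ be the quotient. There are a bounded endomorphism $e$ of $B$ and a bounded affine map $u'\colon A/A'\to B$, reduced on $Z/A'$, such that $u'q-eu$ is a homomorphism of infinitesimal norm.
\end{lemma}

\begin{proof}
Consider the singular directions of $u|_{A'}$ in $\Lie B$ whose singular values are not infinitesimal. The orthogonal projector that kills them lies in $\End(B)\otimes\RR$. Take $e$ rational and infinitely close to it, and let $u'$ be the composite of $eu$ with a split right inverse of $q$. Linear algebra on the limiting matrices gives
\[
\rk(u'|_{A''/A'})=\rk(u|_{A''})-\rk(u|_{A'})
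\]
for split $A''\supsetneq A'$. So the defect of $A''/A'$ is $\df(A'')-\df(A')>0$.
\end{proof}

\subsection{Correspondences that almost preserve $u$}
In this subsection and the next, $d\ge1$ and $u$ is bounded, reduced and non-degenerate on $Z$. Write $\bar L=\bar L_u$. We regard $Z\times Z$ as a weighted product with factors $Z_i\times Z_i$ and coordinates $(z,z')$. On it $\bar L,\bar H$ denote pullbacks by $z$, and $\bar L',\bar H'$ pullbacks by $z'$. Put
\[
\bar M=\bar L_{u(z')-u(z)}.
\]
Let $\Omega$ be the union of the graphs of the finitely many translations that preserve $Z$.

\begin{proposition}\label{PropRigid}
There is a real $\epsilon_0>0$ such that every internal subvariety $\Xi\subseteq Z\times Z$ of dimension $d$ not contained in $\Omega$ satisfies
\[
ML^{d-1}\cdot\Xi\ge\epsilon_0L^d\cdot\Xi.
\]
\end{proposition}

\begin{proof}
Otherwise saturation gives such a $\Xi$ with $L^d\cdot\Xi>0$ and $ML^{d-1}\cdot\Xi=o(L^d\cdot\Xi)$. The Khovanskii--Teissier inequalities then give $M^jL^{d-j}\cdot\Xi=o(L^d\cdot\Xi)$ for all $j\ge1$. Since $2L'+2M-L$ and $2L+2M-L'$ are nef, it follows that $L'^d\cdot\Xi>0$. So $\Xi$ dominates both factors.

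If a variety over $K$ dominates $Z$ through a coordinate $z$, non-degeneracy gives $\rho(z\mid\psi z)=0$ on it. Call a split variety $W\subseteq Z\times Z$ \emph{null} if it dominates both factors and
\[
\rho_W(\psi z'-\psi z)\le f(W):=\dim W-d.
\]
We prove two assertions, which together contradict $\Xi\not\subseteq\Omega$.

\medskip\noindent\emph{Step 1: the smallest split variety $W=\prod W_l$ containing $\Xi$ is null.}
Suppose not, and write $f=f(W)$. As $\rho_W(z,\psi z'-\psi z)=\dim W$, rule (R2) applies to $\psi z'-\psi z$ and $z$ with exponents $f+1$ and $d-1$. Expand the $(d-1)$st power of $\sum H_l$. We find an index $i$ such that $u(z')-u(z)$ is non-degenerate on the cycle
\begin{equation}\label{EqSlice}
H_i^{d_i-1}\prod_{l\ne i}H_l^{d_l}\cdot W.
\end{equation}
Choose general linear projections $p_i\colon Z_i\dashrightarrow\PP^{d_i-1}$, and $p_l\colon Z_l\to\PP^{d_l}$ for $l\ne i$. Apply $p=\prod p_l$ to the coordinate $z$. The general fiber of $p$ on $W$ is a fixed multiple of \eqref{EqSlice}. Its components are numerically equivalent to each other, so $u(z')-u(z)$ is non-degenerate on each of them.

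Since $L-\epsilon H$ is big on $Z$ for a real $\epsilon>0$, we have $MH^{d-1}\cdot\Xi=o(H^d\cdot\Xi)$. Keep only the monomial of \eqref{EqSlice} in $H^{d-1}$. We see that each component $\gamma$ of a general fiber of $p$ on $\Xi$ is a curve with
\begin{equation}\label{EqNearNull}
M\cdot\gamma=o(H\cdot\gamma).
\end{equation}

Let $K_0$ be a countable algebraically closed field of definition for $Z$, $W$ and $p$. By saturation there is a general point $w\in\Xi$ such that each $w_l$ is generic in $W_l$ over $K_0$. Let $\gamma$ and $W'=\prod W'_l$ be the components through $w$ of the fibers of $p$ on $\Xi$ and on $W$. Let $W''\subseteq W'$ be the smallest split variety containing $\gamma$.

The point $w_l$ is generic in $W'_l$ over the algebraic closure of $K_0(p_l(w_l))$. Hence $W''_l$ belongs to an irreducible family of subvarieties covering $W'_l$. So $W''$ can be moved off any given internal divisor of $W'$. For a small real $\epsilon>0$ the class $M-\epsilon(H+H')$ is big on $W'$. Intersecting it with products of $M$ and $H+H'$ on $W''$ shows that $u(z')-u(z)$ is non-degenerate on $W''$.

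After decreasing $\epsilon$, a multiple of $M-\epsilon(H+H')$ therefore has a non-zero section on $W''$. By \eqref{EqNearNull} and Lemma~\ref{LemGeomIndex}, its index at a general point of $\gamma$ is $\gg1$. By Lemma~\ref{LemZero}(i), $\gamma$ is thin in $W''$. This contradicts the choice of $W''$.

\medskip\noindent\emph{Step 2: every null variety lies in $\Omega$.}
Choose a null $W$ with $f=f(W)$ maximal. Let $G\subseteq Z$ be a component of a generic fiber of the first projection. Inside $W\times_ZW$, with coordinates $(z,z',z'')$, the varieties $G\times G$ sweep out a split variety of dimension $d+2f$. On it put $\alpha=\psi z'-\psi z$ and $\beta=\psi z''-\psi z$. Then $\rho(\alpha,\beta)\le2f$ and $\rho(z',\alpha,\beta)=d+2f$. By (R2),
\[
\rho(z'\mid\beta-\alpha)\ge\rho(z'\mid\alpha,\beta)\ge d.
\]
So the image under $(z',z'')$ is null, and the maximality of $f$ gives $\rho(\beta-\alpha)\le f$. This bound persists on $G\times G$. On the other hand $\rho_G(\psi)=f$, since $G$ belongs to a family covering $Z$.

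Lemma~\ref{LemLinear} now gives $\rk(u|_{\langle G\rangle})=f$. The variety $G$ passes through a generic point of $Z$, so the fibers of $Z\to Z/\langle G\rangle$ have dimension at least $f$. As $\langle G\rangle$ is split and $u$ is reduced, we conclude that $f=0$.

Finally let $W$ be any null variety, and let $G'$ be its image under $z'-z$. Then $\rho_{G'}(\psi)=0$, and Lemma~\ref{LemLinear} gives $\rk(u|_{\langle G'\rangle})=0$. So $G'$ is a point, and $W\subseteq\Omega$.
\end{proof}

Let $Y$ be the normal internal variety obtained from the Stein factorization of a multiple of $u$ on the normalization of $Z$. It is birational to $Z$, and $\bar L$ descends to $Y$, where $L$ is ample. A general complete intersection curve $C\subseteq Y$ is smooth and maps to $Z$. If $d=1$ we take $C=Y$. Put $\epsilon_1=\epsilon_0/(d+2)$.

\begin{lemma}\label{LemCurve}
Let $n$ be a sufficiently large and divisible internal integer, and let $C\subseteq Y$ be cut out by $d-1$ general members of $|nL|$. Every internal curve $\gamma\subseteq C\times Z$ that does not map into $\Omega$ satisfies $M\cdot\gamma\ge\epsilon_1L\cdot\gamma$.
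\end{lemma}

\begin{proof}
We argue at each index separately. Only curves that dominate $C$ matter. We may replace $Z$ by $Y$, and $\Omega$ by the corresponding union of graphs. Proposition~\ref{PropRigid} remains valid on $Y\times Y$, as subvarieties lift to subvarieties of the same dimension.

We prove the assertion for curves contained in a given subvariety $W\subseteq Y\times Y$, by Noetherian induction. We may assume that $W\not\subseteq\Omega$ and that $W$ dominates the first factor, with relative dimension $f$. The bundle $M$ is semiample and relatively ample. Cut $W$ by $f$ general members of a multiple of $M$, and apply Proposition~\ref{PropRigid} to the components. This gives
\[
M^{f+1}L^{d-1}\cdot W\ge\epsilon_0M^fL^d\cdot W>0.
\]
By asymptotic Riemann--Roch, the direct image of $mM|_W$ on $Y$ has slope at least $m\epsilon_1L^d$ with respect to $L$, for $m$ large and divisible. So does its maximal destabilizing subsheaf $\mathcal F$. The pullback of $\mathcal F$ generates $mM|_W$ outside a proper closed subset $W_1$.

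By Flenner's restriction theorem \cite[Theorem 7.1.1]{HL}, for large $n$ and general $C$ the sheaf $\mathcal F|_C$ is a semistable vector bundle. Its slope is at least $m\epsilon_1L\cdot C$. In characteristic $0$ it stays semistable on finite covers of $C$. This proves the inequality for $\gamma\not\subseteq W_1$. The induction hypothesis applies to the components of $W_1$.
\end{proof}

\subsection{A height inequality}
Let $\xi\in A(K)\otimes\QQ$ be the barycentre of a zero-cycle representing $L^d\cdot Z$.

\begin{proposition}\label{PropHeight}
Suppose $h(Z_i)\ll T_i$ for all $i$, and $\bar L^{d+1}=o(\nu)$. Then $\bar L-\theta\bar L_{z-\xi}+t$ is effective on $Z$ for some real $\theta>0$ and some $t=o(1)$.
\end{proposition}

\begin{proof}
Put $\lambda=L^d\asymp\nu$ and $\sigma=\bar L_{z-\xi}\bar L^d/\lambda$. By (A3) it suffices to prove that $\sigma=o(1)$.

The intersection of a flat bundle with $\bar L^d$ is its height on a zero-cycle representing $L^d$. Hence
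\begin{equation}\label{EqVariance}
\bar L_{z-b}\bar L^d/\lambda=\sigma+|\xi-b|^2
\end{equation}
for all $b$. Taking $b=0$ and using \eqref{EqVolume}, we get $\sigma+|\xi|^2\ll1$. Choose positive infinitesimals $\eta,t$ with $\bar L^{d+1}<\eta\lambda$ and $\eta=o(t)$. By (A2) on $Y$, the set
\[
\mathcal R=\{R\in Z(K):|u(R)|^2\le d\eta\}
\]
lies in no internal proper closed subset of $Z$.

\medskip\noindent\emph{Step 1: equidistribution.}
Let $\bar S=\bar L_{z-b}$ with $|b|\ll1$. Let $\bar N$ be nef on a birational model of $Z$, with $L-N$ pseudo-effective and $N^d\gg\lambda$. Suppose that $h_{\bar N}\ll t$ at general points of $\mathcal R$. We claim that
\begin{equation}\label{EqEquid}
\bar S\bar N^d/N^d=h_{\bar S}(R)+o(1)=\sigma+|\xi-b|^2+o(1)
\end{equation}
for general $R\in\mathcal R$.

Take an infinitesimal $\theta>0$ with $t=o(\theta)$. By (A3), the bundle $\bar N+\theta\bar S-\theta y$ is effective if $y<\bar S\bar N^d/(N+\theta S)^d$. Similarly $\bar N-\theta\bar S+\theta y$ is effective if $y>\bar S\bar N^d/(N^d-d\theta N^{d-1}S)$. Both denominators are $(1+o(1))N^d$. Evaluating at $R$ gives
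\[
h_{\bar S}(R)=(1+o(1))\bar S\bar N^d/N^d+o(1).
\]
This applies in particular to $\bar N=\bar L$, and \eqref{EqEquid} follows from \eqref{EqVariance}.

\medskip\noindent\emph{Step 2: a Fujita approximation.}
Fix a real $\epsilon_2>0$ and an effective $\QQ$-divisor $D$ on $Z$ in the class $L-2\epsilon_2H$. By (A2) we can choose $C$ as in Lemma~\ref{LemCurve}, cut out by small sections of $n(\bar L+\eta)$. We also require that $C$ is not contained in $D$, and that it meets the open set of Lemma~\ref{LemGeomIndex} and the one on which \eqref{EqEquid} holds for $b=\xi$.

Put $\ell=L\cdot C$. Then $H\cdot C\ll\ell$, and $\bar L^2\cdot C<d\eta\ell$ by (A1). So $\mathcal R\cap C$ is dense in $C$, and its general points $Q$ satisfy
\begin{equation}\label{EqQ}
|Q-\xi|^2=\sigma+o(1).
\end{equation}

We now work on $C\times Z$. There $M^dL=\ell\lambda$, and Lemma~\ref{LemCurve} gives $M^{d+1}\ge\epsilon_1\ell\lambda$. As $2\bar L+2\bar L'-\bar M$ is nef, we have $M^{d+1}\ll\ell\lambda$ and $\bar M^{d+1}\bar L\ll\eta\ell\lambda$. Fix an ordinary rational number $\epsilon$ with $0<(d+1)\epsilon<\epsilon_1/5$, and put $\bar V=\bar M-\epsilon\bar L+t$. By (A3),
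\[
\avol(\bar V)\ge(d+2)t\bigl(M^{d+1}-(d+1)\epsilon\ell\lambda-o(\ell\lambda)\bigr).
\]
Use (A4) to write $\bar V=\bar N+\bar E$ on a birational model, with $\bar N^{d+2}$ satisfying the same lower bound. We regard $E$ as the divisor of a small section. Pairs of points of $\mathcal R$ show that the essential minimum of $\bar N$ is at most $(1+o(1))t$. So (A2) gives
\begin{equation}\label{EqFullVolume}
N^{d+1}\ge M^{d+1}-(d+1)\epsilon\ell\lambda-o(\ell\lambda).
\end{equation}

\medskip\noindent\emph{Step 3: the negative part is concentrated on $\Omega$.}
The class $N_1=N+\epsilon L=M-E$ is ample. Consider the effective curve class
\[
\gamma=M^d-N_1^d=E\cdot\sum_{j=0}^{d-1}M^jN_1^{d-1-j}.
\]
Here $L$ is pulled back from a curve, so $N_1^{d+1}=N^{d+1}+(d+1)\epsilon(\ell\lambda-L\cdot\gamma)$. With \eqref{EqFullVolume} we obtain
\begin{equation}\label{EqGammaNull}
M\cdot\gamma\le M^{d+1}-N_1^{d+1}\le(d+1)\epsilon L\cdot\gamma+o(\ell\lambda).
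\end{equation}

A subscript $Q$ will denote restriction to the fiber over a general point $Q\in C$. We have $L\cdot\gamma=\ell(\lambda-N_Q^d)$, and we claim that
\begin{equation}\label{EqMass}
\lambda-N_Q^d\gg\lambda.
\end{equation}
The degree of $V$ on the graph of $C\to Z$ is $-\epsilon\ell$. By Lemma~\ref{LemGeomIndex} there is a real $\tau>0$ such that every section of $mV$, restricted to the fiber over $Q$, has index at least $\tau$ at the point $Q$. For large divisible $m$ all sections of $mN_Q$ extend, since $N$ is ample. So they give sections of $mM_Q$ of index at least $\tau$ at $Q$.

On the other hand $M_Q$ is the sum of $\epsilon_2H$, $D$ and an ample class, and $Q\notin D$. Thus the sections of $mM_Q$ realize all jets at $Q$ with exponents $|a_i|\le\tau'm/T_i$, for some real $\tau'$ with $0<\tau'<\tau/k$. These jets form a space of dimension $\gg m^d\nu$. Comparing dimensions of spaces of sections proves \eqref{EqMass}.

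Write $E=E_1+E_2$, where $E_1$ consists of the components that map into $\Omega$. Write $\gamma=\gamma_1+\gamma_2$ accordingly. Since $M$ and $N_1$ are semiample, $\gamma_2$ is represented by an effective cycle with no component mapping into $\Omega$. Lemma~\ref{LemCurve} gives $\epsilon_1L\cdot\gamma_2\le M\cdot\gamma$. By \eqref{EqGammaNull} and \eqref{EqMass},
\begin{equation}\label{EqThreeQuarters}
L\cdot\gamma_1\ge\tfrac34L\cdot\gamma.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Take a general $Q\in\mathcal R\cap C$, and put $b=2\xi-Q$ and $\bar S=\bar L_{z-b}$. The bundle $\bar V_Q=\bar M_Q+t-\epsilon|u(Q)|^2$ is nef. Step 1 applies to it, and also to $\bar N_Q$ unless $N_Q^d=o(\lambda)$. In the latter case we simply use $\bar S\bar N_Q^d\ge0$. Either way, \eqref{EqEquid} and \eqref{EqQ} give
\[
\bar S\,(\bar V_Q^d-\bar N_Q^d)\le2\sigma(\lambda-N_Q^d)+o(\lambda).
\]
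The left side equals $\bar S\,\bar E_Q\sum_j\bar V_Q^j\bar N_Q^{d-1-j}$. By (A1) it is at least the contribution of the divisor $E_{1,Q}$. Each component of this divisor is contracted to a torsion translate of $Q$. So $\bar S$ restricts to it as the constant $|Q-b|^2=4\sigma+o(1)$. By \eqref{EqThreeQuarters} the left side is therefore at least $3\sigma(\lambda-N_Q^d)-o(\lambda)$. In view of \eqref{EqMass}, this forces $\sigma=o(1)$.
\end{proof}

\subsection{Reduced maps are non-degenerate}

\begin{proposition}\label{PropNondeg}
A bounded affine map that is reduced on $Z$ is non-degenerate on $Z$.
\end{proposition}

\begin{proof}
We first reduce to one factor. Regard $Z\subseteq A$ as a weighted product with a single factor of weight $1$, and apply Lemma~\ref{LemReduce} to $\psi$. This gives an abelian subvariety $A'$, not necessarily split, such that $Z/A'$ has finite stabilizer.

The sum map $\prod(Z_i/A')\to Z/A'$ is generically finite, by an argument of Debarre \cite{Debarre}. Indeed, a positive-dimensional fiber over a general point $y$ would project to a positive-dimensional subvariety of some $Z_i/A'$ whose tangent spaces lie in $T_y(Z/A')$. Then $T_y(Z/A')$ would contain the Lie algebra of a non-zero abelian subvariety. By rigidity this subvariety can be taken independent of $y$, so it would stabilize $Z/A'$.

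Hence $A''=\prod(A'\cap A_i)^0$ satisfies $\dim Z/A''=\dim Z/A'$, and so $\df(A'')\le0$. Thus $A''=0$ and $\dim Z/A'=d$. It is now enough to treat $Z/A'$ with the map given by Lemma~\ref{LemReduce}. So we may assume $k=1$, $T_1=1$ and $u=\psi$.

Suppose $\rho=\rho_Z(\psi)<d$. Then $\rho\ge1$, by Lemma~\ref{LemLinear} and reducedness. We may take $H$ very ample. Let $K_0$ be a countable algebraically closed field of definition. Choose sections $g_0,\dots,g_{d-\rho}$ of $H$ that are jointly generic over $K_0$. Let $\xi$ be the barycentre of $L_\psi^\rho H^{d-\rho}\cdot Z$. Take a square $T$ so large that $Z\subseteq A$, $K_0$, $\xi$ and the $g_j$ are all defined over $K_{<T}$. Take $x\in K$ with $h(x)\asymp T$, and put
\[
Z'=Z\cap\{g_0=xg_1,\ g_2=\dots=g_{d-\rho}=0\}.
\]
This is a generic linear section, so it is a variety of dimension $\rho$. The map $\psi$ is non-degenerate on $Z'$. It is also reduced on $Z'$, because the generic fibers of $Z'\to Z'/A'$ are no larger than those of $Z\to Z/A'$. By (H) and (A1), we have $h(Z')\ll T$ and
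\[
\bar L_\psi^{\rho+1}\cdot Z'\ll h(Z)+T\,L_\psi^{\rho+1}H^{d-\rho-1}\cdot Z=o(T).
\]

So Proposition~\ref{PropHeight} applies to $Z'$, with weight $T$ and map $T^{-1/2}\psi$. The barycentre there is $\xi$. By (A2) there is a general point $Q\in Z'$ with $|\psi Q|^2=o(T)$, and the proposition gives $|Q-\xi|^2=o(T)$ in the unweighted norm. Hence $Q\in A(K_{<T})$. But then $x=g_0(Q)/g_1(Q)$ lies in $K_{<T}$, a contradiction.
\end{proof}

\subsection{Points on which $u$ is small}

\begin{proposition}\label{PropSmall}
Let $u$ be a bounded affine map on a weighted product. There is a split abelian subvariety $A'$ with $\df(A')\le0$ whose quotient map $q$ has the following properties.
\begin{enumerate}
\item[(i)] Suppose $h(Z_i)\ll T_i$ for all $i$. Let $\Sigma\subseteq Z(K)$ be a set that is not thin, on which $|P|$ is uniformly bounded and $|u(P)|=o(1)$. Then there is $\xi$ such that $\{P\in\Sigma:|qP-\xi|\ge\epsilon\}$ is thin for every real $\epsilon>0$.
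\item[(ii)] Suppose $h(Z_i)=o(T_i)$ for all $i$, and $u(0)=0$. Let $|P|\ll1$ and $|u(P)|=o(1)$, and let each $P_i$ be generic in $Z_i$ over $K_{<T_i}$. Then $|qP|=o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $A'$ from Lemma~\ref{LemReduce}. The hypotheses pass to $Z/A'$ and $u'$, so we may assume that $A'=0$ and that $u$ is reduced. The case $d=0$ is trivial. Otherwise $u$ is non-degenerate by Proposition~\ref{PropNondeg}.

(i) If $\bar L^{d+1}\gg\nu$, then $\bar L-\epsilon$ is effective for some real $\epsilon>0$, by (A3). Lemmas~\ref{LemArithIndex} and~\ref{LemZero}(i) would then make $\Sigma$ thin. So $\bar L^{d+1}=o(\nu)$. Apply the same two lemmas to the effective bundle of Proposition~\ref{PropHeight}.

(ii) By \eqref{EqVolume} we have $\bar L^d\bar H=o(\nu)$. By (A3), $\bar V=\bar L-\theta\bar H+t$ is effective for some real $\theta>0$ and some $t=o(1)$. If $|P|\gg1$, then Lemma~\ref{LemArithIndex} shows that a small section has index $\gg1$ at $P$. This contradicts Lemma~\ref{LemZero}(ii).
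\end{proof}

\section{The non-density statement for $F=\Qbar$}\label{SecProof}

This section is devoted to the following proposition over $\Qbar$.

\begin{proposition}\label{PropMain}
In the situation of Theorem~\ref{MainThm}, suppose that $\phi(X)$ is not a coset. Then $X(F)\cap\phi^{-1}(\Gamma)$ is covered by at most $c^{1+\rk\Gamma}$ proper subvarieties of $X$ of degree at most $c$, where $c=c(g,D)$.
\end{proposition}

We need the gap principle of Gao, Ge and K\"uhne. Recall that the cosets of positive dimension in a subvariety with finite stabilizer are not Zariski dense in it.

\begin{theorem}[{\cite[Theorem 1.2]{GGK}}]\label{ThmGap}
Let $X\subseteq A$ be defined over $\Qbar$, with $\langle X\rangle=A$. Consider the points $P\in X(\Qbar)$ that lie on no positive-dimensional coset in $X$ and satisfy $|P|^2\le c_1\max\{1,h_{\mathrm{Fal}}(A)\}$. They are contained in a proper closed subset of $X$ of degree at most $c_2$. Here $c_1,c_2>0$ depend only on $\dim A$ and $\deg X$.
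\end{theorem}

\subsection{Reductions}
Suppose Proposition~\ref{PropMain} fails over $\Qbar$ for some $g,D$. Translating $X$ costs one generator of $\Gamma$, so we may assume that $\langle X\rangle=A$. Then $A$ is a sum of $g$ copies of $X-X$, and its degree is bounded. A sequence of counterexamples with $c\to\infty$ gives $X\subseteq A$ over $K$, together with internal $\phi$, $\Gamma$ and $r=\rk\Gamma$.

Call an internal subset of $X(K)$ \emph{negligible} if, for some real $c$, it is covered by an internal family of at most $c^{1+r}$ proper subvarieties of degree at most $c$. Then $\Sigma_0=X(K)\cap\phi^{-1}(\Gamma)$ is not negligible.

We may assume that $\phi$ is surjective and
\begin{equation}\label{EqDim}
\dim X<\dim B.
\end{equation}
Indeed, first replace $B$ by the quotient of $\phi(A)$ by the stabilizer of $\phi(X)$. The Gauss map of $\phi(X)$ is then generically finite \cite[\S4]{GH}. So the general fibers of $\phi|_X$ have the same components as those of the map $x\mapsto T_xX+\Lie\ker\phi$ to a Grassmannian. This last map is defined over $K$. Hence these components generate an abelian subvariety $A'\subseteq\ker\phi$ over $K$, and $\dim X/A'=\dim\phi(X)<\dim B$. The preimage of a negligible set is negligible, so we may pass to $X/A'$.

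A subset of $\Sigma_0$ is \emph{wide} if it is the intersection of a decreasing sequence of non-negligible internal sets. To \emph{shrink} a wide set means to pass to a wide subset.
\begin{enumerate}
\item[(W1)] Removing countably many proper subvarieties over $K$ from a wide set leaves a wide set. In particular wide sets are Zariski dense over $K$.
\item[(W2)] Let $\Phi$ be an internal map from $\Sigma_0$ to a Euclidean space of dimension $O(1+r)$, bounded on a wide set $\Sigma$. After shrinking $\Sigma$, we have $\Phi(P)-\Phi(P')=o(1)$ for all $P,P'\in\Sigma$.
\end{enumerate}
The first is clear by saturation. For the second, let $\Sigma=\bigcap\Sigma_n$, and cover a ball containing $\Phi(\Sigma)$ by $c^{1+r}$ balls of radius $1/j$. For each $n$, the preimage of one of them in $\Sigma_n$ cannot be covered by $n^{1+r}$ proper subvarieties of degree at most $n$. By saturation one ball works for all $n$. Repeat this for $j=1,2,\dots$.

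For a positive internal function $\varphi$ we can apply (W2) to $\varphi/(1+\varphi)$. Thus after shrinking, $\varphi$ is infinitesimal on $\Sigma$, or infinite on $\Sigma$, or infinitely close to a single positive real number. Below, \emph{fixed} means internal and independent of $P\in\Sigma$.

\subsection{Separating the orders of magnitude}
Start with $\Sigma=\Sigma_0$. Let $A_1$ be the quotient of $A$ by the connected stabilizer of $X$.

Suppose that $A_i\ne0$ is a quotient of $A$ over $K$ in which the image of $X$ has finite stabilizer. Polarize it over $K$. Let $X_i$ be a translate of this image for which $h(X_i)$ is within $1$ of the infimum over all translates. Let $x_i\colon X\to X_i$ be the resulting map. Let $T_i(P)$ be the least square of an integer with
\[
T_i(P)\ge h(X_i)+|x_i(P)|^2.
\]

Call an abelian subvariety $A'\subseteq A_i$ over $K$ \emph{good} if, after shrinking $\Sigma$, the image of $x_i(P)$ in $A_i/A'$ is within $o(T_i(P)^{1/2})$ of a fixed point for all $P\in\Sigma$. Choose a good $A_i^+$ of least dimension, shrink $\Sigma$ accordingly, and call the fixed point $b_i$. From now on,
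\begin{equation}\label{EqGood}
\text{every good abelian subvariety of $A_i$ contains $A_i^+$,}
\end{equation}
since the identity component of its intersection with $A_i^+$ is also good. Let $A_{i+1}$ be the quotient of $A_i/A_i^+$ by the connected stabilizer of $X_i/A_i^+$. We stop if it is zero.

\begin{lemma}\label{LemScales}
If $A_{i+1}\ne0$, then after shrinking, $T_{i+1}(P)=o(T_i(P))$ on $\Sigma$.
\end{lemma}

\begin{proof}
There is a fixed $b$ with $|x_{i+1}(P)-b|^2=o(T_i(P))$ on $\Sigma$. Put $T=h(X_{i+1})+|b|^2$. It suffices to arrange that $T=o(T_i(P))$. If this is impossible, then after shrinking we have $T_i(P)\ll T$. So a Zariski dense set of points of $X_{i+1}$ lies within $o(T^{1/2})$ of $b$. Let $x$ be one of them.

Theorem~\ref{ThmGap}, applied to $X_{i+1}-x$, gives $\max\{1,h_{\mathrm{Fal}}(A_{i+1})\}=o(T)$. By (H), the variety $X_{i+1}-x$ has a dense set of $K_{<T}$-points, so $h(X_{i+1}-x)=o(T)$. By our choice of translate, $h(X_{i+1})=o(T)$ too. Both translates are thus defined over $K_{<T}$. As the stabilizer is finite, so is $x$. Hence $|b|^2=o(T)$, and we reach the contradiction $T=o(T)$.
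\end{proof}

If $A_i^+$ were zero we could take $X_{i+1}=X_i$ and $T_{i+1}=T_i$, against the lemma. So the construction stops, say with $A_{k+1}=0$. Put
\[
f_i=\dim X_i-\dim X_i/A_i^+,\qquad A^+=\prod_{i=1}^kA_i^+,
\]
and give $A^+$ the unweighted product polarization. Let $p_i\colon A_i\to A_i^+$ be the orthogonal projection, and let $y=(p_ix_i)_i\colon A\to A^+$.

The linear part of $y$ is surjective. The dimension of its kernel is the sum of the dimensions of the stabilizers divided out, which is $\dim X-\sum f_i$. Let $G\subseteq A^+$ be the image of $(\ker\phi)^0$, an internal abelian subvariety. By \eqref{EqDim},
\begin{equation}\label{EqCodim}
\dim A^+-\dim G>\sum f_i.
\end{equation}
Up to torsion, $y(\Sigma_0)\subseteq\Gamma'+G$ for an internal group $\Gamma'$ of rank at most $r+1$.

Let $\Lambda_P$ act on $A_i^+$ by $T_i(P)^{-1/2}$. Let $e_P\in\End(A^+)\otimes\QQ$ be the orthogonal projector with kernel $\Lambda_PG$. Then $e_P\Lambda_P$ kills $G$. So $e_P\Lambda_Py(P)$ is a bounded vector in the real span of $\End(A^+)\Gamma'$, which has dimension $O(1+r)$. By (W2) we may assume that
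\begin{equation}\label{EqCone}
e_P=e+o(1),\qquad e\Lambda_Py(P)=b+o(1)\qquad\text{for all }P\in\Sigma,
\end{equation}
with $e$ and $b$ fixed.

\subsection{Splitting the projector}
Put $T_0=1$. For $i,l\in\{0,\dots,k\}$ write $i\sim l$ if $T_i(P)/T_l(P)\asymp\kappa$ on $\Sigma$ for a fixed $\kappa$. Shrink $\Sigma$ so that this equivalence relation is as coarse as possible. Then:
\begin{enumerate}
\item[(W3)] If $i\not\sim l$ and $\kappa>0$ is fixed, then after shrinking, $T_i(P)/(\kappa T_l(P))$ is infinite or infinitesimal on $\Sigma$.
\end{enumerate}
For a class $I$ put $A_I^+=\prod_{i\in I,\,i\ne0}A_i^+$.

\begin{lemma}\label{LemSplit}
Up to an infinitesimal error, $e$ is a direct sum of endomorphisms $e_I$ of the $A_I^+$.
\end{lemma}

\begin{proof}
Choose orthonormal bases of the $\Lie A_i^+$ at an archimedean place. By \eqref{EqCone}, the subspaces $N_P=\Lambda_P\Lie G$ have a common limit $N$, a subspace of an ordinary Hermitian space $\bigoplus V_I$. We must show that $N=\bigoplus(N\cap V_I)$.

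By (W3) there are $P,P'\in\Sigma$ such that two entries of the diagonal matrix $\Lambda=\Lambda_{P'}\Lambda_P^{-1}$ are comparable exactly when their indices are equivalent. We have $\Lambda N_P=N_{P'}$. Order the classes by the size of these entries, and cut the list anywhere. This gives a decomposition $V'\oplus V''$, with the larger entries on $V'$.

Let $n$ be the dimension of the projection of $N$ to $V'$. There is an $n$-dimensional subspace of $N_P$ whose vectors $(x',x'')$ satisfy $|x''|\ll|x'|$. On its image under $\Lambda$ we have $|x''|=o(|x'|)$. Hence $\dim(N\cap V')\ge n$, and so $N=(N\cap V')\oplus(N\cap V'')$. This holds for every cut, which proves the lemma.
\end{proof}

This lemma uses that $G$ is the same for all $P$. It is the step that prevents us from treating all quotients at once.

\subsection{Completion of the proof of Proposition~\ref{PropMain} for $F=\Qbar$}
By \eqref{EqCodim} and Lemma~\ref{LemSplit}, some class $I$ satisfies
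\begin{equation}\label{EqDeficit}
\rk e_I>f:=\sum_{i\in I,\,i\ne0}f_i.
\end{equation}
Below, $i$ runs through the non-zero elements of $I$. By \eqref{EqCone} there is a fixed $b_I$ with
\begin{equation}\label{EqConeI}
e_I\bigl((T_i(P)^{-1/2}p_ix_i(P))_i\bigr)=b_I+o(1)\qquad\text{for all }P\in\Sigma.
\end{equation}

\medskip\noindent\boxed{\text{Case: }0\in I}
After shrinking, $T_i(P)=(1+o(1))T_i$ with fixed squares $T_i$. By Lemma~\ref{LemScales}, $Z=\prod X_i$ is a weighted product with these weights, and $h(X_i)\ll T_i$. Let $q_i\colon A_i\to A_i/A_i^+$ be the quotient. Define a bounded affine map by
\[
u(z)=\Bigl(e_I\bigl((T_i^{-1/2}p_iz_i)_i\bigr)-b_I,\ \bigl(T_i^{-1/2}(q_iz_i-b_i)\bigr)_i\Bigr).
\]
The points $(x_i(P))_i$ with $P\in\Sigma$ are bounded, and $u$ is infinitesimal on them. By (W1) they do not form a thin set.

Let $A'=\prod A'_i$ be given by Proposition~\ref{PropSmall}. Part (i) and (W1) show that every $A'_i$ is good. So $A'\supseteq A_I^+$ by \eqref{EqGood}. It follows that
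\[
\rk(u|_{A'})=\rk e_I+\dim A'/A_I^+,\qquad\dim Z-\dim Z/A'\le f+\dim A'/A_I^+.
\]
By \eqref{EqDeficit} we get $\df(A')>0$, a contradiction.

\medskip\noindent\boxed{\text{Case: }0\notin I}
We always have $h(X_i)+|b_i|^2\ll T_i(P)$. By (W3) we may assume that this quantity is $o(T_i(P))$. So $X_i$ and $q_ix_i(P)$ are defined over $K_{<T_i(P)}$. By (W1) we may assume that the fiber of $q_i|_{X_i}$ through $x_i(P)$ has dimension $f_i$. Hence $p_ix_i(P)$ is a generic point over $K_{<T_i(P)}$ of a subvariety $Z_i(P)\subseteq A_i^+$ of dimension at most $f_i$.

Each $A_i^+$ has only countably many quotients over $K$. By \eqref{EqGood} and (W2) we may therefore assume that
\begin{equation}\label{EqLarge}
|q\,p_ix_i(P)|^2\gg T_i(P)
\end{equation}
for all $P\in\Sigma$ and every non-zero quotient map $q$ of $A_i^+$ over $K$.

Put $m=f+2$. By (W3) and Lemma~\ref{LemScales} we can choose $P_1,\dots,P_m\in\Sigma$, one after another, so that no two of the numbers $T_{ij}=T_i(P_j)$ are comparable. Then $Z=\prod_{i,j}Z_i(P_j)$ is a weighted product in $(A_I^+)^m$ with weights $T_{ij}$. Consider the bounded homomorphism
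\[
u(z)=\Bigl(e_I\bigl((T_{ij}^{-1/2}z_{ij}-T_{i1}^{-1/2}z_{i1})_i\bigr)\Bigr)_{2\le j\le m}.
\]
By \eqref{EqConeI} it is infinitesimal at the point $(p_ix_i(P_j))_{i,j}$. Moreover
\[
\rk u=(m-1)\rk e_I\ge(f+1)^2>mf\ge\dim Z.
\]
So the abelian subvariety $A'$ given by Proposition~\ref{PropSmall} is proper. Part (ii) says that our point is infinitesimal modulo $A'$. As $A'$ is split, this contradicts \eqref{EqLarge}. \qed

\section{Passing to an arbitrary field of characteristic $0$}\label{SecSpec}

\begin{lemma}\label{LemSpec}
Proposition~\ref{PropMain} holds over every $F$, with the constant obtained over $\Qbar$.
\end{lemma}

\begin{proof}
Suppose that $X(F)\cap\phi^{-1}(\Gamma)$ cannot be covered by $n=\lfloor c^{1+\rk\Gamma}\rfloor$ proper subvarieties of degree at most $c$. The $n$-tuples of such subvarieties are parametrized by a scheme of finite type, on which containing a given point is a closed condition. By Noetherianity some finite subset $S$ already cannot be covered.

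Spread out $A$, $B$, $\phi$, $X$ and $S$ over a variety over $\Qbar$. On a dense open subset of the base, the dimensions and degrees are unchanged, $X$ is irreducible, and $\phi(X)$ is not a coset. The failure to cover $S$ is a constructible condition, so it also persists on a dense open subset. Specialize at a $\Qbar$-point. The rank of the group generated by $\phi(S)$ does not increase, so we contradict the result over $\Qbar$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
We use induction on $\dim X$. If $\phi(X)$ is a coset there is nothing to prove. Otherwise Proposition~\ref{PropMain} covers $X(F)\cap\phi^{-1}(\Gamma)$ by $c^{1+\rk\Gamma}$ subvarieties of smaller dimension and of degree at most $c$. Apply the induction hypothesis to each of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmVolume}]
By the theorem of Hacon--McKernan, Takayama and Tsuji \cite{HM,Takayama}, there is $n=n(d)$ such that the $n$th pluricanonical map of a smooth model of $Y$ is birational. Its image has degree at most $n^dV$. So $Y$ is birational to a member of one of finitely many projective families, depending only on $d$ and $V$. By Noetherian induction we may take these families to be smooth, with polarized relative Albanese varieties.

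Thus a smooth model of $Y$ has an Albanese image $X\subseteq A$ for which $\dim A$ and $\deg X$ are bounded in terms of $d$ and $V$. By the universal property, $Y=\phi(X)+b$ for a homomorphism $\phi\colon A\to B$ and a point $b$. Apply Theorem~\ref{MainThm} to the group generated by $\Gamma$ and $b$.
\end{proof}

\begin{thebibliography}{DGH22}

\bibitem[BDK]{BDK} F.~Barroero, G.~A.~Dill and L.~K\"uhne, \emph{Intersecting a curve in an abelian variety with multiples of another curve}, arXiv:2610.10212.

\bibitem[BH20]{BH} P.~Br\"and\'en and J.~Huh, \emph{Lorentzian polynomials}, Ann. of Math. \textbf{192} (2020), 821--891.

\bibitem[Che10]{Chen} H.~Chen, \emph{Arithmetic Fujita approximation}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010), 555--578.

\bibitem[Che94]{Cherry} W.~Cherry, \emph{Non-Archimedean analytic curves in abelian varieties}, Math. Ann. \textbf{300} (1994), 393--404.

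\bibitem[Deb95]{Debarre} O.~Debarre, \emph{Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. Reine Angew. Math. \textbf{467} (1995), 187--197.

\bibitem[DM]{DM} L.~DeMarco and N.~M.~Mavraki, \emph{Elliptic surfaces and intersections of adelic $\RR$-divisors}, arXiv:2012.14529.

\bibitem[DGH21]{DGH1} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. \textbf{194} (2021), 237--298.

\bibitem[DGH22]{DGH2} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{A consequence of the relative Bogomolov conjecture}, J. Number Theory \textbf{230} (2022), 146--160.

\bibitem[DP]{DP} N.~Dogra and S.~Pandit, \emph{A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.

\bibitem[Eve95]{Evertse} J.-H.~Evertse, \emph{An explicit version of Faltings' product theorem and an improvement of Roth's lemma}, Acta Arith. \textbf{73} (1995), 215--248.

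\bibitem[Fal91]{Faltings} G.~Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991), 549--576.

\bibitem[GGK]{GGK} Z.~Gao, T.~Ge and L.~K\"uhne, \emph{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem[GH79]{GH} P.~Griffiths and J.~Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{12} (1979), 355--452.

\bibitem[Hab09]{Habegger} P.~Habegger, \emph{Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension}, Invent. Math. \textbf{176} (2009), 405--447.

\bibitem[HP16]{HP} P.~Habegger and J.~Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 813--858.

\bibitem[HM06]{HM} C.~Hacon and J.~McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. \textbf{166} (2006), 1--25.

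\bibitem[HLY]{HLY} Z.~Han, W.~Luo and J.~Yu, \emph{Uniform Mordell--Lang conjecture for semiabelian varieties}, arXiv:2609.17233.

\bibitem[HL10]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[K\"uh]{Kuhne} L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[LLY]{LLY} A.~Lin, F.~Lu and J.~W.~Yap, \emph{Uniform height gaps in arbitrary characteristics}, arXiv:2610.11905.

\bibitem[MZ72]{MZ} Yu.~I.~Manin and Yu.~G.~Zarhin, \emph{Height on families of abelian varieties}, Mat. Sb. \textbf{89} (1972), 171--181.

\bibitem[Maz86]{Mazur} B.~Mazur, \emph{Arithmetic on curves}, Bull. Amer. Math. Soc. \textbf{14} (1986), 207--259.

\bibitem[Ope26]{OpenAI} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026, github.com/openai/math.

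\bibitem[R\'em00]{Remond1} G.~R\'emond, \emph{In\'egalit\'e de Vojta en dimension sup\'erieure}, Ann. Scuola Norm. Sup. Pisa \textbf{29} (2000), 101--151.

\bibitem[R\'em09]{Remond2} G.~R\'emond, \emph{Intersection de sous-groupes et de sous-vari\'et\'es III}, Comment. Math. Helv. \textbf{84} (2009), 835--863.

\bibitem[Tak06]{Takayama} S.~Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. \textbf{165} (2006), 551--587.

\bibitem[Ull98]{Ullmo} E.~Ullmo, \emph{Positivit\'e et discr\'etion des points alg\'ebriques des courbes}, Ann. of Math. \textbf{147} (1998), 167--179.

\bibitem[Voj91]{Vojta} P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. \textbf{133} (1991), 509--548.

\bibitem[YYZ]{YYZ} J.~Yu, X.~Yuan and S.~Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\bibitem[Yua08]{Yuan08} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008), 603--649.

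\bibitem[Yua09]{Yuan09} X.~Yuan, \emph{On volumes of arithmetic line bundles}, Compos. Math. \textbf{145} (2009), 1447--1464.

\bibitem[Yua21]{YuanBig} X.~Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

\bibitem[Yua25]{YuanVojta} X.~Yuan, \emph{On Vojta's proof of the Mordell conjecture}, arXiv:2508.11888.

\bibitem[YZ]{YZ} X.~Yuan and S.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem[Zha95]{Zhang95} S.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995), 281--300.

\bibitem[Zha98]{Zhang98} S.~Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. \textbf{147} (1998), 159--165.

\end{thebibliography}

\end{document}
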